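\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathbb D}

\begin{document}
\title[Crossing of an arbitrary boundary by a random walk]
{Two-sided estimates for the instant of crossing an arbitrary boundary
by an arbitrary random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_g$ be the first time at which a random walk $S_n$ exceeds $g(n)$.
We determine $-\log\pr(T_g>n)$ up to absolute constant factors, with no
assumptions on the increments, on $g$ or on $n$. The answer is the sum of a
series of Spitzer's type and a large deviation action. The same series gives a
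necessary and sufficient test for $S_n>g(n)$ to occur infinitely often. This
extends the Kolmogorov--Erd\H os--Feller test to all random walks and all
boundaries.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $X,X_1,X_2,\ldots$ be i.i.d. real random variables, and put $S_0=0$ and
$S_n=X_1+\cdots+X_n$. For a function $g:\mathbb N\to(-\infty,\infty]$ define
$$
T_g:=\min\{n\ge1:S_n>g(n)\},\qquad p_n:=\pr(S_n>g(n)).
$$
(A lower boundary is handled by passing to $-S_n$.) We want to know whether
$\pr(T_g>n)$ tends to zero, and how fast.

For $g(n)=vn$ there is an answer for every random walk, namely the
Sparre Andersen--Spitzer identity \cite{Sp}:
\begin{equation}\label{spitzer}
\sum_{n=0}^\infty z^n\pr(T_g>n)=\exp\Big\{\sum_{k=1}^\infty\frac{z^k}{k}(1-p_k)\Big\},
\qquad -\log\pr(T_g=\infty)=\sum_{k=1}^\infty\frac{p_k}{k}.
\end{equation}
Curved boundaries have been treated one regime at a time. Greenwood and Novikov
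\cite{GN} and Denisov and Wachtel \cite{DW} gave integral tests under which
$\pr(T_g>n)/\pr(T_0>n)$ has a finite positive limit. For oscillating
asymptotically stable walks with norming sequence $c_n$, Denisov, Sakhanenko and
Wachtel \cite{DSW} showed that this ratio is slowly varying when $g(n)=o(c_n)$,
and sharpened the tests. Aurzada, Kramm and Savov \cite{AKS} studied L\'evy
processes and the boundaries $\pm t^\gamma$, $\gamma<1/2$, without Spitzer's
condition. For square-root boundaries see \cite{GP,DSTW}.

For higher boundaries the main question is whether $S_n>g(n)$ infinitely often.
If the walk is centred with finite variance, this is decided by the tests of
Kolmogorov, Erd\H os \cite{Er} and Feller \cite{F1}; see also \cite{Ei}. Exact
tests are known as well for boundaries crossed by a single jump \cite{F2} and
for stable subordinators \cite{Br}. Without assumptions on the distribution, the
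classical results \cite{F3,Ke,Kl,Pr,EL} concern limit points and upper limits of
suitably normed sums. This is less precise, since $\limsup S_n/g(n)=1$ is
compatible with either answer. Finally, for any Markov chain a hitting
probability is comparable to a Martin capacity \cite{BPP}. This replaces the
question by a minimisation problem over measures on space-time.

In this paper we find the order of $\log\pr(T_g>n)$ for all walks and all
boundaries. Throughout, $c$ and $C$ are positive \emph{absolute} constants,
which may change from line to line, and $x\asymp y$ means $cy\le x\le Cy$.
Intervals of time are sets of integers.

Subtracting a constant from $X$ and the corresponding linear function from $g$
does not change $T_g$. So we may and do assume that zero is a median of $X$. For
$\ell\in\D:=\{2,4,8,\ldots\}$ put
$$
a_\ell:=\inf\Big\{a>0:\e\min\Big(\frac{X^2}{a^2},1\Big)\le\frac1\ell\Big\},\qquad
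\psi_\ell(x):=\max\Big(-1,\min\Big(\frac{x}{a_\ell},1\Big)\Big),
$$
with $\psi_\ell(x):=\operatorname{sign}x$ if $a_\ell=0$. The number $a_\ell$ is
the usual scale of the fluctuations of $S_\ell$, cf.\ \cite{Pr}. We have
$\e\psi_\ell^2(X)\le1/\ell$, with equality if $a_\ell>0$. For a finite set
$B\subset\mathbb N$ we compare the first two truncated sample moments with their
expectations:
$$
d_\ell(B):=\ell\max_{i=1,2}\Big|\frac1{|B|}\sum_{k\in B}\psi_\ell^i(X_k)-\e\psi_\ell^i(X)\Big|.
$$
With $\varepsilon=1/100$ define
\begin{equation}\label{tau}
\tau_n:=n\wedge\min\{\ell\in\D:d_\ell((0,n])>\varepsilon\},\qquad N_n:=n/\tau_n .
\end{equation}
Thus $\tau_n$ is the shortest time scale on which the sample $X_1,\ldots,X_n$
looks biased. It does not depend on $g$ or on the order of the increments. One
may think of $N_n$ as the effective number of summands responsible for the value
of $S_n$. For normal increments it is typically of order $1+S_n^2/n$, whereas
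one very large jump does not make it large.

For $m\in\D$ let $\Delta_m:=(2m,4m]$. Let $\mathcal I_m$ be the family of all
intervals $(i\ell,(i+1)\ell]\subset\Delta_m$ with $i\in\mathbb N$, $\ell\in\D$
and $\ell\le m$. For $n\le\infty$ our first functional is
\begin{equation}\label{Gamma}
\Gamma_n:=\sum_{k\le4\wedge n}p_k+\sum_{m\in\D}\ \sum_{I\in\mathcal I_m}\
\max_{k\in I,\,k\le n}\pr\big(S_k>g(k),\ \tau_m=|I|\big),
\end{equation}
where $\max\emptyset=0$. The second functional accounts for large deviations.
Call a time $k\le n$ \emph{hard} if $p_k>1/2$. Let $t_0=0$, and let
$t_1<\cdots<t_\nu$ be those $t\in\{1,2,4,\ldots\}$ for which $k/4\le t<2k$ for
some hard $k$. Put $\Lambda_r(v):=-\log\pr(S_r\le vr)$ and
\begin{equation}\label{J}
J_n:=\inf\sum_{i=1}^\nu\Lambda_{t_i-t_{i-1}}(v_i).
\end{equation}
The infimum is taken over the polygonal lines $\varphi$, with $\varphi(0)=0$ and
slope $v_i$ between $t_{i-1}$ and $t_i$, such that $\varphi(k)\le g(k)$ for all
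hard $k$. If there are no hard times then $J_n=0$.

\begin{theorem}\label{T1}
For every random walk, every boundary $g$ and every $n\ge1$,
\begin{equation}\label{main}
c\,(\Gamma_n+J_n)\le-\log\pr(T_g>n)\le C\,(\Gamma_n+J_n).
\end{equation}
\end{theorem}

There is no additive error in \eqref{main}, so the estimate is also informative
when crossing is unlikely. In particular, it yields an exact upper and lower
class test.

\begin{corollary}\label{C1}
For every random walk and every boundary $g$,
$$
\pr(T_g\le n)\asymp\min(1,\Gamma_n),\qquad n\ge1.
$$
Moreover, $\pr(S_n>g(n)\text{ i.o.})$ equals $0$ if $\Gamma_\infty<\infty$ and
equals $1$ if $\Gamma_\infty=\infty$.
\end{corollary}

Outside the zone of large deviations the term $J_n$ can be omitted.

\begin{corollary}\label{C2}
Let $0<\delta<1$. If $p_k\le1-\delta$ for all $k\le n$, then
\begin{equation}\label{moderate}
c\,\Gamma_n\le-\log\pr(T_g>n)\le C\log(e/\delta)\,\Gamma_n .
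\end{equation}
If also $p_k\ge\delta$ for all $k\le n$, and $n\ge2$, then
$$
n^{-C\log(e/\delta)}\le\pr(T_g>n)\le n^{-c\delta}.
$$
\end{corollary}

For example, every walk with a continuous distribution stays below its medians
with a probability lying between two universal powers of $n$.

The maxima in \eqref{Gamma} are there because $g$ may have narrow downward
spikes. Such spikes are excluded if $g$ is finite and, for some
$\kappa\in(0,1]$,
\begin{equation}\label{reg}
\pr\big(S_r\le g(k)-g(k-r)\big)+\pr\big(S_r\ge g(k+r)-g(k)\big)\ge\kappa,
\qquad 1\le r<k.
\end{equation}
This holds with $\kappa=1$ for every walk if $g$ is concave. It holds for every
increasing $g$ if $\inf_r\pr(S_r\le0)>0$, and for every decreasing $g$ if
$\inf_r\pr(S_r\ge0)>0$. Hence it covers all monotone boundaries for symmetric
walks, and for walks with $\pr(S_n\ge0)\to\rho\in(0,1)$ as in \cite{DW}. Under
\eqref{reg}, $\Gamma_n$ reduces to Spitzer's series from \eqref{spitzer} with
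the extra weight $N_k$:
$$
\Theta_n:=\sum_{k=1}^n\frac1k\,\e[N_k;\,S_k>g(k)].
$$

\begin{theorem}\label{T2}
If \eqref{reg} holds, then $c\,\Theta_n\le\Gamma_n\le C\kappa^{-1}\Theta_{2n}$
for all $n$. In particular,
$$
\pr(S_n>g(n)\text{ i.o.})=0\quad\Longleftrightarrow\quad
\sum_{n=1}^\infty\frac1n\,\e[N_n;\,S_n>g(n)]<\infty .
$$
\end{theorem}

If the right tail of $X$ is not too heavy, the test can be written in terms of
the numbers $p_k$ alone. For $p_k>0$ put $L_k:=\log(e/p_k)$, and define
$$
w(n):=\max\Big\{\frac{p_kL_k}{k}:\ p_k>0,\ \ k-\frac{k}{2L_k}\le n\le k\Big\}.
$$

\begin{theorem}\label{T3}
Let $g$ be arbitrary. For every random walk, $\sum_nw(n)<\infty$ implies
$\pr(S_n>g(n)\text{ i.o.})=0$. If $\e(X^+)^{2+\delta}<\infty$ for some
$\delta>0$, then $\sum_nw(n)=\infty$ implies $\pr(S_n>g(n)\text{ i.o.})=1$.
\end{theorem}

Nothing is assumed here about the left tail. If $p_n$ decreases, then
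$w(n)=n^{-1}p_n\log(e/p_n)$. For standard normal increments and
$g(n)=\sqrt n\,x_n$ with $x_n\uparrow\infty$, we recover Kolmogorov's series
$\sum n^{-1}x_ne^{-x_n^2/2}$.

\begin{remark}
No test involving only the $p_k$ can be valid for all walks. Choose $g$ so that
$p_k=(\log k)^{-1}(\log\log k)^{-3/2}$ for large $k$. For normal increments,
$g$ is crossed infinitely often by Theorem~\ref{T3}. For Cauchy increments,
$g(k)=k\cot(\pi p_k)$, and $S_k/g(k)\to0$ a.s.\ by \cite{F2}. So some further
characteristic, such as $N_k$, is unavoidable.
\hfill$\diamond$
\end{remark}

\begin{remark}
Theorem~\ref{T1} gives the order of $\log\pr(T_g>n)$, but not the value of a
persistence exponent. Where the results of \cite{DW,DSW,DSTW} apply, they are
more precise. We have not tried to obtain good constants.
\hfill$\diamond$
\end{remark}

The proofs use neither a limiting process nor an estimate for $p_k$. They rest
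on the fact that $\{S_k>g(k)\}$ is invariant under permutations of
$X_1,\ldots,X_k$. Given this event, however improbable it is, the path is
obtained by sampling without replacement. Over times shorter than $\tau_k$ such
a path is comparable to a typical one, and all crossings can be charged to a
single instant. Over longer times it has a bias which fresh increments do not
share, so that crossings at distant instants are almost disjoint events. We
combine this with three classical tools: the first-entrance argument of L\'evy
and Ottaviani, the second moment method, and the maximal correlation inequality
of Dembo, Kagan and Shepp \cite{DKS}.

\section{Proof of Theorem \ref{T1}}

Write $A_k:=\{S_k>g(k)\}$. For a finite set $B$ let $\G(B)$ be the
$\sigma$-field of events invariant under permutations of $(X_k)_{k\in B}$. Given
$\G(B)$, these variables appear in a uniformly random order. We use two standard
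facts repeatedly.

\emph{Hoeffding's comparison} \cite[Theorem 4]{Ho}. The expectation of a convex
function of a sample sum is not larger for sampling without replacement than for
sampling with replacement. In particular, the exponential inequalities of
Bernstein and Hoeffding hold without replacement.

\emph{Harris' inequality} \cite{EPW}. If finitely many events are all decreasing
(or all increasing) in $X_1,X_2,\ldots$, then the probability of their
intersection is at least the product of their probabilities.

\subsection{Estimates for samples}

\begin{lemma}\label{L.sample}
Let $\ell\in\D$ and $0<\alpha<\beta\le1$. Let $B_1,B_2$ be non-empty subsets of
a finite set $B$. Then
\begin{align}
\pr(d_\ell(B)>\alpha)&\le4\exp\{-c\alpha^2|B|/\ell\},\label{iid}\\
\pr\big(d_\ell(B_1)>\beta,\ d_\ell(B_2)\le\alpha\,\big|\,\G(B)\big)
&\le8\exp\{-c(\beta-\alpha)^2\min_i|B_i|/\ell\}.\label{swr}
\end{align}
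\end{lemma}

\begin{proof}
The variables $\psi_\ell(X)$ and $\psi_\ell^2(X)$ are bounded by one and have
second moments at most $1/\ell$. Hence \eqref{iid} is Bernstein's inequality.

Put $d=d_\ell(B)$ and $\eta=(\beta-\alpha)/6$. In the population
$(X_k)_{k\in B}$ the same two functions have second moments at most
$(1+d)/\ell$. Therefore
$$
\pr\big(|d_\ell(B_i)-d|>\eta(1+d)\,\big|\,\G(B)\big)\le4\exp\{-c\eta^2|B_i|/\ell\},
\quad i=1,2.
$$
Suppose that neither deviation occurs and that $d_\ell(B_2)\le\alpha$. Then
$1+d\le(1+\alpha)/(1-\eta)\le3$, and so $d_\ell(B_1)\le\alpha+6\eta=\beta$.
\end{proof}

Summing \eqref{iid} over the scales $\ell\le n/x$, we get
\begin{equation}\label{Ntail}
\pr(N_n\ge x)\le Ce^{-cx},\qquad x\ge1.
\end{equation}

\begin{lemma}\label{L.local}
Let $\ell\in\D$, $\ell\ge4$, and put $a=a_\ell$, $b=a_\ell\e\psi_\ell(X)$. Then
\begin{align}
\pr(S_r\ge rb+a/20)&\ge c,&&\ell/2\le r\le2\ell,\label{up}\\
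\pr(|S_r-rb|>a/40)&\le Cr/\ell,&&r\ge1.\label{small}
\end{align}
Moreover, if $m\ge2\ell$ then, on the event $\{d_\ell((0,m])\le1/50\}$,
\begin{equation}\label{down}
\pr\big(S_\ell\le\ell b+a/40\,\big|\,\G((0,m])\big)\ge c.
\end{equation}
\end{lemma}

\begin{proof}
Write $\psi=\psi_\ell$ and $W=\sum_{k\le r}(\psi(X_k)-\e\psi(X))$. We have
$\pr(|X|>a)\le1/\ell$, and $S_r=rb+aW$ if $|X_k|\le a$ for all $k\le r$. Thus
\eqref{small} follows from Chebyshev's inequality.

If $a=0$, then \eqref{up} holds because
$\pr(S_r=0)\ge(1-1/\ell)^{2\ell}\ge1/16$. Let $a>0$. Zero is a median of $X$, so
the Cauchy--Schwarz inequality gives $(\e\psi(X)^\pm)^2\le\e\psi^2(X)/2$. Hence
$v:=\e W^2\in[1/4,2]$ and $\e W^4\le3v^2+4v\le19v^2$. By H\"older's inequality,
$$
\e W^+=\frac12\e|W|\ge\frac{v^{3/2}}{2(\e W^4)^{1/2}}\ge\frac1{2\sqrt{76}}>\frac1{18}.
$$
Since $\e W^+\le1/20+(v\pr(W\ge1/20))^{1/2}$, we obtain $\pr(W\ge1/20)\ge c$.
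The event $\{\min_{k\le r}X_k\ge-a\}$ has probability at least $1/16$, and
$S_r\ge rb+aW$ on it. Both events are increasing, so \eqref{up} follows from
Harris' inequality.

If $d_\ell((0,m])\le1/50$, then at most $1.02m/\ell$ of the values
$X_1,\ldots,X_m$ exceed $a$. A sample of size $\ell$ avoids them with
probability at least $(1-3/\ell)^\ell\ge4^{-4}$. Given this, it is a uniform
sample from the other values, and $S_\ell\le a\sum_{k\le\ell}\psi(X_k)$. The
removed values have $\psi=1$, so their removal does not increase the population
means of $\psi$ and $\psi^2$. Consequently $\sum_{k\le\ell}\psi(X_k)$ has
conditional mean at most $\ell\e\psi(X)+1/50$ and conditional variance at most
$1.02$. By Cantelli's inequality, it is at most $\ell\e\psi(X)+1/40$ with
probability at least $c$. This proves \eqref{down}.
\end{proof}

The next lemma charges all crossings in a short interval to one instant.

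\begin{lemma}\label{L.transfer}
Let $m,\ell\in\D$, $4\le\ell\le m/2$, and let $a,b$ be as in
Lemma~\ref{L.local}. Suppose that a non-empty set $K\subset\Delta_m$ and an
integer $s$ satisfy
\begin{equation}\label{dominate}
|k-s|\le\ell/2,\qquad g(s)-sb\le g(k)-kb+a/40\qquad\text{for all }k\in K.
\end{equation}
Let $E\subset\{d_\ell((0,m])\le1/50\}$ be a symmetric event depending only on
$X_1,\ldots,X_m$. Then
$$
\pr\Big(E\cap\bigcup_{k\in K}A_k\Big)\le C\pr(E\cap A_s)+Ce^{-cm/\ell}p_s .
$$
\end{lemma}

\begin{proof}
We may assume that $g(s)<\infty$. Put $t=s+\ell$, so that $t>2m$, and let
$$
F:=\{S_t>g(s)+\ell b+a/40\}.
$$
If $k\in K$, $A_k$ occurs and $S_t-S_k\ge(t-k)b+a/20$, then $F$ occurs by
\eqref{dominate}. Decomposing according to the first $k\in K$ for which $A_k$
occurs and using \eqref{up}, we get
\begin{equation}\label{tr1}
\pr\Big(E\cap\bigcup_{k\in K}A_k\Big)\le C\pr(E\cap F).
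\end{equation}

It remains to go back from $t$ to $s$. Cut each of the disjoint intervals
$(0,m]$ and $(t-m,t]$ into $L=m/\ell$ pieces of length $\ell$. Call a piece
\emph{low} if the increment of the walk over it is at most $\ell b+a/40$. Let
$G_1$ and $G_2$ be the numbers of low pieces in the two intervals, and let $H$
be the event that $(s,t]$ is low. Then $F\cap H\subset A_s$.

Denote the constant in \eqref{down} by $4\theta$. On $E$, the conditional mean
of $G_1$ given $\G((0,m])$ is at least $4\theta L$. As $G_1\le L$, the
conditional probability of $\{G_1\ge2\theta L\}$ is at least $2\theta$. Since
$E\cap F\in\G((0,m])$, it follows that
\begin{equation}\label{tr2}
2\theta\,\pr(E\cap F)\le\pr(E,F,G_2\ge\theta L)+\pr(F,G_1\ge2\theta L,G_2<\theta L).
\end{equation}
Permutations of the pieces of $(t-m,t]$ preserve $E$, $F$ and $G_2$. Hence the
first term on the right is at most
$\theta^{-1}\pr(E\cap F\cap H)\le\theta^{-1}\pr(E\cap A_s)$.

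For the second term, condition on $S_t$ and $G=G_1+G_2$. The low pieces then
form a uniformly chosen subset of size $G$ of all $2L$ pieces. By Hoeffding's
inequality, $G_1-G_2\ge\theta L$ has conditional probability at most $e^{-cL}$.
The conditional probability of $H$ is $G/(2L)$. So the second term is at most
$$
e^{-cL}\pr(F,G\ge2\theta L)\le\theta^{-1}e^{-cL}\pr(F\cap H)\le\theta^{-1}e^{-cL}p_s .
$$
Together with \eqref{tr1} and \eqref{tr2}, this proves the lemma.
\end{proof}

\subsection{Crossing within one block}
For $m\in\D$ put
$$
\pi_m:=\pr\Big(\bigcup_{k\in\Delta_m}A_k\Big),\qquad
p^*_m:=\max_{k\in\Delta_m}p_k,\qquad
\gamma_m:=\sum_{I\in\mathcal I_m}\gamma(I),
$$
where $\gamma(I):=\max_{k\in I}\pr(A_k,\tau_m=|I|)$. Summing over the intervals
which contain a given $k$, we see that $p_m^*\le\gamma_m$. Clearly, also
$p^*_m\le\pi_m$. There are $2L$ intervals of length $m/L$ in $\mathcal I_m$, so
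\begin{equation}\label{geom}
\sum_{I\in\mathcal I_m}e^{-cm/|I|}\le C.
\end{equation}

\begin{proposition}\label{P.block}
We have $\pi_m\asymp\gamma_m$. This remains true if $\tau_m$ is defined by
\eqref{tau} with any $\varepsilon\in[1/200,1/50]$.
\end{proposition}

\begin{proof}
\emph{Upper bound.} The intervals of any fixed length cover $\Delta_m$.
Therefore
$$
\pi_m\le\sum_{I\in\mathcal I_m}\pr\Big(\{\tau_m=|I|\}\cap\bigcup_{k\in I}A_k\Big).
$$
If $|I|\le4$, the summand is at most $4\gamma(I)$. Let $|I|=2\ell\ge8$. On
$E=\{\tau_m=2\ell\}$ we have $d_\ell((0,m])\le\varepsilon$. Cut $I$ into four
intervals $K$ of length $\ell/2$, and apply Lemma~\ref{L.transfer} to each of
them, with $s\in K$ minimising $g(k)-kb$. This bounds the summand by
$C\gamma(I)+Ce^{-cm/|I|}p_m^*$. By \eqref{geom} and $p^*_m\le\gamma_m$, we get
$\pi_m\le C\gamma_m$.

\emph{Lower bound.} The two intervals of length $m$ contribute at most $2\pi_m$
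to $\gamma_m$. Fix $\ell\in\D$ with $\ell<m$, and put $L=m/\ell$ and
$E=\{\tau_m=\ell\}$. On $E$ we have $d_\ell((0,m])>\varepsilon$. Let
$k_1<\cdots<k_{2L}$ be points at which the maxima $\gamma(I)$, $|I|=\ell$, are
attained. Define
$$
H_i:=E\cap A_{k_i}\cap\{d_\ell((m,k_i])>\varepsilon/2\}.
$$
Since $A_{k_i}\in\G((0,k_i])$, inequality \eqref{swr} with $B=(0,k_i]$ gives
\begin{equation}\label{bl1}
\pr(E\cap A_{k_i})\le\pr(H_i)+Ce^{-cL}p^*_m .
\end{equation}

Let $i<j$ and $R=\{d_\ell((k_i,k_j])>\varepsilon/4\}$. Note that
$k_j-k_i\ge(j-i-1)\ell$. The events $R$ and $H_i$ are independent, so
\eqref{iid} yields
$$
\pr(H_i\cap R)\le Ce^{-c(j-i)}\pr(H_i).
$$
On the other hand, $H_j\in\G((m,k_j])$. Applying \eqref{swr} with
$B=B_1=(m,k_j]$ and $B_2=(k_i,k_j]$, we get
$$
\pr(H_j\cap R^c)\le Ce^{-c(j-i)}\pr(H_j).
$$
Hence $\pr(H_i\cap H_j)\le Ce^{-c(j-i)}(\pr(H_i)+\pr(H_j))$. For
$Z=\sum_i1_{H_i}$ this means that $\e Z^2\le C\e Z$. By the Cauchy--Schwarz
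inequality,
$$
\sum_i\pr(H_i)=\e Z\le C\pr(Z>0)\le C\pr\Big(\{\tau_m=\ell\}\cap\bigcup_{k\in\Delta_m}A_k\Big).
$$
The events on the right are disjoint for different $\ell$. Summing over $\ell$
and using \eqref{bl1} and \eqref{geom}, we obtain
$\gamma_m\le C\pi_m+Cp_m^*\le C\pi_m$.
\end{proof}

By \eqref{Ntail}, $\gamma(I)\le\min(p^*_m,Ce^{-cm/|I|})$. Bounding the minimum
by the geometric mean and using \eqref{geom}, we get a maximal inequality valid
for every walk and every boundary:
\begin{equation}\label{maximal}
\pi_m\le C\sqrt{p^*_m}.
\end{equation}

\subsection{Staying below a straight line}

\begin{lemma}\label{L.line}
For every random walk, every real $v$ and every integer $r\ge1$,
$$
\pr\big(S_k\le vk\text{ for all }k\in[r/8,8r]\big)\ge c\,\pr(S_r\le vr)^C .
$$
\end{lemma}

\begin{proof}
The median plays no role here, so we may take $v=0$. Let $q=\pr(S_r\le0)>0$. If
$r<64$, the claim follows from $\pr(X\le0)\ge q/r$. Otherwise put
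$\ell=\lfloor r/64\rfloor$, so that $r/128\le\ell\le r/64$.

Let $\G=\G((0,r])$ and $Y_i=S_i-iS_r/r$. On $\{S_r\le0\}$ we have $S_i\le Y_i$.
Given $\G$, the $Y_i$ are partial sums of a sample without replacement from a
centred population. Let $\sigma^2$ be the sum of squares of this population, and
put
$$
\mu:=\e[Y_\ell^+|\G]=\e[Y_\ell^-|\G].
$$
We claim that
\begin{equation}\label{line1}
\pr\Big(\max_{i\le\ell}Y_i\le4\mu\,\Big|\,\G\Big)\ge\frac12,\qquad
\pr(Y_\ell\le-\mu/2\,|\,\G)\ge c .
\end{equation}
This is trivial if $\sigma=0$, so let $\sigma>0$. The first inequality is Doob's
inequality for the martingale $Y_i/(r-i)$ at the level $4\mu/r$. For the second,
note that
$$
\e[Y_\ell^2|\G]=\frac{\ell(r-\ell)}{r(r-1)}\sigma^2\asymp\sigma^2,
$$
and that $\e[Y_\ell^4|\G]\le4\sigma^4$ by Hoeffding's comparison. H\"older's
inequality gives $\mu\ge c\sigma$. It remains to apply the Paley--Zygmund
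inequality to $Y_\ell^-$.

Let $x\ge0$ be a median of $\mu$ under $\pr(\,\cdot\,|S_r\le0)$. By
\eqref{line1},
$$
\pr\Big(\max_{i\le\ell}S_i\le4x\Big)\ge q/4,\qquad\pr(S_\ell\le-x/2)\ge cq .
$$
By Harris' inequality, these two events occur together with probability at least
$cq^2$. So, with probability at least $(cq^2)^{1024}$, they occur for the
increments of the walk on each of the first $1024$ intervals of length $\ell$.
In that case $S_k\le-\lfloor k/\ell\rfloor x/2+4x\le0$ for
$8\ell\le k\le1024\ell$. This range contains $[r/8,8r]$.
\end{proof}

\subsection{Lower bound for $\pr(T_g>n)$}
In this subsection and the next one we fix $n$ and set $g(k)=\infty$ for $k>n$.
Then $\Gamma_n=p_1+\cdots+p_4+\sum_m\gamma_m$.

Suppose first that $p_k\le1-\delta$ for all $k$. In a block $\Delta_m$ on which
$g$ is not identically infinite, choose $r$ minimising $g(k)/k$.
Lemma~\ref{L.line} with $v=g(r)/r$ gives $1-\pi_m\ge c\delta^C$. Considering the
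cases $\pi_m\le1/2$ and $\pi_m>1/2$ separately, we infer that
$$
-\log(1-\pi_m)\le C\log(e/\delta)\,\pi_m .
$$
The same holds with $p_k$ in place of $\pi_m$. By Harris' inequality and
Proposition~\ref{P.block},
\begin{equation}\label{easy}
\pr(T_g>n)\ge\exp\{-C\log(e/\delta)\,\Gamma_n\}.
\end{equation}

Now let $g$ be arbitrary. Raising the boundary does not increase $\Gamma_n$. So
\eqref{easy} with $\delta=1/2$, applied to the boundary made infinite at the
hard times, yields
\begin{equation}\label{nothard}
\pr(S_k\le g(k)\text{ for all $k$ which are not hard})\ge e^{-C\Gamma_n}.
\end{equation}

We call $t_1,\ldots,t_\nu$ nodes. The hard times in $\Delta_m$ produce the nodes
$m,2m,4m$, and if there is such a time then $\gamma_m\ge p^*_m>1/2$. The hard
times $k\le4$ produce nodes among $1,2,4$. Therefore
\begin{equation}\label{nodes}
\nu\le6\Gamma_n .
\end{equation}
Put $r_i=t_i-t_{i-1}$. Call $i$ \emph{marked} if
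$(t_{i-2},t_{i-1},t_i)=(m,2m,4m)$ for some $m$. Every hard time is a node or
lies in $(t_{i-1},t_i)$ for a marked $i$.

Let $\varphi$ be admissible in \eqref{J}, and put
$\lambda_i=\Lambda_{r_i}(v_i)$. The event
$\{S_{t_i}-S_{t_{i-1}}\le v_ir_i\}$ has probability $e^{-\lambda_i}$. For marked
$i$, by Lemma~\ref{L.line}, the event
$$
\{S_k-S_m\le\min(v_{i-1},v_i)(k-m)\text{ for all }k\in[2m,4m]\}
$$
has probability at least $ce^{-C(\lambda_{i-1}+\lambda_i)}$. If all these
decreasing events occur, then $S_k\le\varphi(k)\le g(k)$ at every hard time. We
apply Harris' inequality, together with \eqref{nothard} and \eqref{nodes}, and
optimise over $\varphi$. The result is
$$
\pr(T_g>n)\ge\exp\{-C(\Gamma_n+J_n)\}.
$$

\subsection{Upper bound for $\pr(T_g>n)$}
We first show that
\begin{equation}\label{ubGamma}
\pr(T_g>n)\le e^{-c\Gamma_n}.
\end{equation}
We use the following case of the inequality from \cite{DKS}: for bounded $f$,
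\begin{equation}\label{dks}
\operatorname{Var}\e[f(S_{4r})|S_r]\le\tfrac14\operatorname{Var}f(S_{4r}).
\end{equation}
Indeed, the four variables $\e[f(S_{4r})|S_{ir}-S_{(i-1)r}]-\e f(S_{4r})$ have
equal norms and are projections of $f(S_{4r})-\e f(S_{4r})$ onto mutually
orthogonal subspaces of $L^2$.

Let $V_m$ be the event that $g$ is not crossed in $\Delta_m$, and put
$$
u_m:=\pr(V_m\cap V_{8m}\cap V_{64m}\cap\cdots|S_{2m}).
$$
Write $\e[u_{8m}|S_{4m}]=\mu+\zeta$ with $\mu=\e u_{8m}$. Since $u_{8m}$ is a
function of $S_{16m}$, \eqref{dks} gives
$\e\zeta^2\le\frac14\operatorname{Var}u_{8m}$. By the Markov property,
$u_m=\e[(\mu+\zeta)1_{V_m}|S_{2m}]$. Using
$(\mu+\zeta)^2\ge\mu^2/2-\zeta^2$, we obtain
\begin{align*}
\e u_m^2&\le\mu^2+\e\zeta^2-\e[(\mu+\zeta)^2;V_m^c]\\
&\le(1-\pi_m/2)\mu^2+2\e\zeta^2\le(1-\pi_m/2)\,\e u_{8m}^2 .
\end{align*}
Iteration gives $\pr(T_g>n)^2\le\e u_m^2\le\exp\{-\frac12\sum_{j\ge0}\pi_{8^jm}\}$.
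Multiplying these bounds for $m=2,4,8$, we get
$\pr(T_g>n)\le\exp\{-\frac1{12}\sum_m\pi_m\}$. Also $\pr(T_g>n)\le e^{-p_k}$ for
$k\le4$. Now \eqref{ubGamma} follows from Proposition~\ref{P.block}.

To bring in $J_n$, we build an admissible polygonal line from the path of the
walk. Put $U_i=(S_{t_i}-S_{t_{i-1}})/r_i$. For marked $i$ put
$$
W_i:=\min_{2m\le k\le4m}\frac{S_k-S_m}{k-m},
$$
and let $W_i=\infty$ for all other $i$. Let $\varphi$ have the random slopes
$v_i=\min(U_i,W_i,W_{i+1})$. Then $\varphi(t_i)\le S_{t_i}$ for every $i$. For
marked $i$ and $k\in[2m,4m]$, we have
$$
\varphi(k)\le\varphi(m)+W_i(k-m)\le S_k .
$$
So $\varphi$ is admissible on $\{T_g>n\}$. With $\xi_i:=\Lambda_{r_i}(v_i)$,
this gives
\begin{equation}\label{ubJ}
\pr(T_g>n)\le\pr(\xi_1+\cdots+\xi_\nu\ge J_n).
\end{equation}

We claim that $\pr(\xi_i>x)\le Ce^{-cx}$. By the definition of $\Lambda$, we
have $\pr(\Lambda_{r_i}(U_i)>x)\le e^{-x}$. It remains to estimate
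$\Lambda_r(W_i)$ for marked $i$ and $r\in\{m,2m\}$. Let $v$ be any number with
$\Lambda_r(v)>x$. By Lemma~\ref{L.line}, applied with $j$ in place of $r$,
$$
\pr(S_j\le vj)\le Ce^{-cx},\qquad m\le j\le3m .
$$
The interval $[m,3m]$ is covered by three blocks and the times $k\le4$. Apply
\eqref{maximal} to the walk $-S_j$ and the boundary equal to $-vj-\eta$ on
$[m,3m]$ and infinite elsewhere, and let $\eta\downarrow0$. This gives
$\pr(W_i\le v)\le Ce^{-cx}$. The set $\{v:\Lambda_r(v)>x\}$ is a left half-line,
so $\pr(\Lambda_r(W_i)>x)\le Ce^{-cx}$, and the claim follows.

The variable $\xi_i$ depends only on the increments in the $i$th interval
between nodes and in its two neighbours. Hence the $\xi_i$ with $i$ in one
residue class modulo $3$ are independent. By H\"older's inequality,
$\e\exp\{c\sum_i\xi_i\}\le C^\nu$ for a sufficiently small $c$. Now \eqref{ubJ}
and \eqref{nodes} give
$$
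-\log\pr(T_g>n)\ge cJ_n-C\Gamma_n .
$$
Adding a large multiple of the inequality $-\log\pr(T_g>n)\ge c\Gamma_n$, we
obtain the left inequality in \eqref{main}. Theorem~\ref{T1} is proved.

\subsection{Proof of Corollaries \ref{C1} and \ref{C2}}
The union bound and Proposition~\ref{P.block} give $\pr(T_g\le n)\le C\Gamma_n$,
and \eqref{ubGamma} gives $\pr(T_g\le n)\ge c\min(1,\Gamma_n)$. If
$\Gamma_\infty<\infty$, then $\sum_m\pi_m<\infty$ and the Borel--Cantelli lemma
applies. If $\Gamma_\infty=\infty$, the series remains divergent when $g$ is
made infinite on $[1,n_0]$. By \eqref{ubGamma}, there is almost surely a
crossing after $n_0$, for every $n_0$. This proves Corollary~\ref{C1}.

The bounds \eqref{moderate} are \eqref{ubGamma} and \eqref{easy}. If
$p_k\ge\delta$ for all $k\le n$, then $p_m^*\le\gamma_m\le C$ implies
$c\delta\log n\le\Gamma_n\le C\log n$. This proves Corollary~\ref{C2}.

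\section{Proof of Theorem \ref{T2}}

\subsection{Changing the size of the sample}
Write $\tau_n^\alpha$ for the variable \eqref{tau} defined with the threshold
$\alpha$. Thus $\tau_n=\tau_n^\varepsilon$ with $\varepsilon=1/100$, and
$\Theta_n=\sum_{k\le n}\e[1/\tau_k;A_k]$.

\begin{lemma}\label{L.size}
Let $m\in\D$, $m<k\le5m$ and $\alpha\in\{\varepsilon/2,\varepsilon\}$. If
$(u,v)=(m,k)$ or $(u,v)=(k,m)$, then
$$
\e[1/\tau_u^{2\alpha};A_k]\le C\,\e[1/\tau_v^{\alpha};A_k].
$$
\end{lemma}

\begin{proof}
Let $\ell\in\D$, $\ell<m$. By \eqref{swr} with $B=(0,k]$,
$$
\pr(A_k,\ d_\ell((0,u])>2\alpha)\le\pr(A_k,\ \tau_v^\alpha\le\ell)+Ce^{-cm/\ell}p_k .
$$
Therefore
\begin{align*}
\e[1/\tau_u^{2\alpha};A_k]
&\le\frac{p_k}{m}+\sum_{\ell\in\D,\,\ell<m}\frac1\ell\,\pr(A_k,\ d_\ell((0,u])>2\alpha)\\
&\le\frac{Cp_k}{m}+2\,\e[1/\tau_v^\alpha;A_k].
\end{align*}
It remains to note that $\tau_v^\alpha\le5m$.
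\end{proof}

\subsection{Comparison of the two series}
The terms with $k\le4$ in $\Gamma_n$ and $\Theta_n$ are comparable, so we only
consider the blocks. Let $\gamma_m^\alpha$ be the inner sum in \eqref{Gamma},
computed with $\tau_m^\alpha$. By Proposition~\ref{P.block}, applied to the
boundary made infinite after $n$,
$\gamma_m^{\varepsilon/2}\asymp\gamma_m^{\varepsilon}\asymp\gamma_m^{2\varepsilon}$.

By Lemma~\ref{L.size},
$$
\sum_{k\in\Delta_m,\,k\le n}\e[1/\tau_k;A_k]
\le C\sum_{I\in\mathcal I_m}\frac1{|I|}\sum_{k\in I,\,k\le n}
\pr(A_k,\tau_m^{\varepsilon/2}=|I|)\le C\gamma_m^{\varepsilon/2}.
$$
Hence $\Theta_n\le C\Gamma_n$. This part does not use \eqref{reg}.

For the converse, fix $I\in\mathcal I_m$ and $k\in I$ with $k\le n$, and put
$E=\{\tau_m^{2\varepsilon}=|I|\}$. We claim that
\begin{equation}\label{average}
\pr(E\cap A_k)\le\frac{C}{\kappa|I|}\sum_{s:\,|s-k|\le|I|/4}
\Big(\pr(E\cap A_s)+e^{-cm/|I|}p_s\Big).
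\end{equation}
This is trivial for $|I|\le4$. Let $|I|=2\ell\ge8$. By \eqref{small}, there is
an absolute constant $c_1\le1/2$ such that $\pr(|S_r-rb|>a/40)<\kappa$ for
$1\le r\le c_1\kappa\ell$. For such $r$, condition \eqref{reg} shows that the
inequalities
$$
g(k)-g(k-r)<rb-a/40,\qquad g(k+r)-g(k)>rb+a/40
$$
cannot both hold. So at least one of the points $s=k\pm r$ satisfies
\eqref{dominate} with $K=\{k\}$. Counting also $s=k$, we have found at least
$c_1\kappa\ell$ such points. Averaging Lemma~\ref{L.transfer} over them, we get
\eqref{average}.

All $s$ in \eqref{average} satisfy $m<s\le5m$ and $s\le2n$. Each $s$ occurs for
at most three intervals of a given length. Summing over $I$ and using
Lemma~\ref{L.size}, we obtain
$$
\gamma_m^{2\varepsilon}\le\frac C\kappa\sum_{m<s\le5m\wedge2n}
\Big(\e[1/\tau_m^{2\varepsilon};A_s]+\frac{p_s}m\Big)
\le\frac C\kappa\sum_{m<s\le5m\wedge2n}\e[1/\tau_s;A_s].
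$$
Summation over $m\in\D$ gives $\Gamma_n\le C\kappa^{-1}\Theta_{2n}$. The last
assertion of the theorem follows from Corollary~\ref{C1}.

\section{Proof of Theorem \ref{T3}}

We call $[k-k/(2L_k),k]$ the window of $k$.

\subsection{Sufficiency of the convergence of $\sum w(n)$}
Fix $m\in\D$. For $j\ge1$ let $K_j=\{k\in\Delta_m:j\le L_k<j+1\}$, and let
$Q_j\subset(m,4m]$ be the union of the windows of the points of $K_j$. We claim
that
\begin{equation}\label{level}
\pr\Big(\bigcup_{k\in K_j}A_k\Big)\le Cje^{-j}\frac{|Q_j|}{m}.
\end{equation}
Let $M\ge2$ be a large absolute constant. If $m<4Mj$, then \eqref{level} follows
from the union bound, since $K_j\subset Q_j$ and $p_k\le e^{1-j}$ on $K_j$.

Otherwise let $\ell$ be the largest element of $\D$ not exceeding $m/(Mj)$, and
put $E=\{d_\ell((0,m])\le1/50\}$. By \eqref{iid}, $\pr(E^c)\le4e^{-j}$ if $M$ is
large enough. Cut $\Delta_m$ into intervals of length $\ell/2$. If one of them
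meets $K_j$, apply Lemma~\ref{L.transfer} to the intersection $K$, with $s\in K$
minimising $g(k)-kb$. This gives $\pr(\bigcup_{k\in K}A_k)\le Ce^{-j}$. The
windows of the points of $K_j$ have length at least $m/(2j)\ge\ell$, so the
preceding interval of length $\ell/2$ lies in $Q_j$. Thus at most $2|Q_j|/\ell$
intervals meet $K_j$, and \eqref{level} follows.

If $j(n)$ is the least $j$ with $n\in Q_j$, then
$$
\frac1m\sum_{j:\,n\in Q_j}je^{-j}\le\frac Cm\,j(n)e^{-j(n)}\le Cw(n).
$$
Summing \eqref{level} over $j$, we get $\pi_m\le C\sum_{m<n\le4m}w(n)$. The
Borel--Cantelli lemma completes the proof of the first assertion.

\subsection{Necessity of the convergence of $\sum w(n)$}
Let $\e(X^+)^{2+\delta}<\infty$. By Corollary~\ref{C1}, it suffices to show that
$\Gamma_\infty<\infty$ implies $\sum w(n)<\infty$. So let
$\Gamma_\infty<\infty$; then $p_k\to0$. If $X$ is degenerate, then $p_k=0$ for
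large $k$ and we are done. Otherwise $h:=\e\min(X^2,1)>0$. Since
$\e\min(X^2/a^2,1)\ge h/a^2$ for $a\ge1$, we have $a_\ell\ge\sqrt{h\ell}$ for
large $\ell$.

The times $k$ with $p_k<k^{-\delta/3}$ contribute $O(n^{-1-\delta/4})$ to
$w(n)$. Consider a large $k\in\Delta_m$ with $p_k\ge k^{-\delta/3}$, so that
$L_k=O(\log k)$. Write the constant in \eqref{up} as $e^{-C_0}$, and choose
$\ell\in\D$ with
$$
2C_0k/L_k\le\ell<4C_0k/L_k .
$$
Then $\ell\to\infty$ and $m/\ell\to\infty$ as $k\to\infty$. Let $a,b$ be as in
Lemma~\ref{L.local}. Cut $(0,k]$ into $\lfloor k/\ell\rfloor$ pieces with
lengths in $[\ell,2\ell]$. By \eqref{up},
$$
\pr\Big(S_k\ge kb+\frac{ak}{50\ell}\Big)\ge e^{-C_0k/\ell}\ge e^{-L_k/2}>p_k .
$$
Hence $g(k)\ge kb+ak/(50\ell)$. It follows that $A_k$ cannot occur if
$d_\ell((0,k])\le1/50$ and $\max_{i\le k}X_i\le a$. On $\{\tau_m>\ell\}$ we have
$d_\ell((0,m])\le1/100$. Therefore, by \eqref{swr},
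$$
\pr(A_k,\tau_m>\ell)\le Ce^{-cm/\ell}p_k+k\pr(X>a)=o(p_k),
$$
where we used $k\pr(X>a)=O(k^{-\delta/2}L_k^{1+\delta/2})$. By \eqref{Ntail},
also $\pr(\tau_m\le k/(ML_k))=o(p_k)$ for a large absolute constant $M$.

Only a bounded number of values of $\tau_m$ lie between $k/(ML_k)$ and $\ell$.
So there is an $I\in\mathcal I_m$ with $k\in I$, $|I|\asymp k/L_k$ and
$\gamma(I)\ge cp_k$. The window of $k$ lies within distance $C|I|$ of $I$.
Consequently, for large $n$,
$$
w(n)\le O(n^{-1-\delta/4})+C\sum_{m\in\D}\sum_{I\in\mathcal I_m}
\frac{\gamma(I)}{|I|}\,1\{\operatorname{dist}(n,I)\le C|I|\}.
$$
The sum over $n$ of the last term is at most $C\Gamma_\infty$.
Theorem~\ref{T3} is proved.

\end{document}
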